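\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newcommand{\cW}{\mathcal{W}}

\title[Decomposing regular graphs into trees]{Decomposing regular graphs without short cycles into arbitrary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $g_0$ such that, for every $m$ and every tree $T$ with $m$ edges, all $2m$-regular graphs and all $m$-regular bipartite graphs of girth at least $g_0$ decompose into copies of $T$. This proves the Graham--H\"aggkvist conjecture for graphs of girth at least $g_0$. The girth previously required for a general tree was its diameter.
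\end{abstract}

\maketitle

\section{Introduction}

Let $G$ and $T$ be graphs. A \emph{$T$-decomposition} of $G$ is a collection of subgraphs of $G$, each isomorphic to $T$, such that every edge of $G$ lies in exactly one of them. The \emph{girth} of $G$ is the length of its shortest cycle.

In 1963 Ringel~\cite{Ringel} conjectured that $K_{2m+1}$ has a $T$-decomposition for every tree $T$ with $m$ edges. For large $m$ this was proved for trees of bounded degree by Joos, Kim, K\"uhn and Osthus~\cite{JKKO}, and for almost all trees by Allen, B\"ottcher, Clemens and Taraz~\cite{ABCT}. It was then proved for all large trees by Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and by Keevash and Staden~\cite{KS}. The host graphs in these results are dense and quasirandom. Graham and H\"aggkvist (see~\cite{Haggkvist,JKW}) proposed that regularity alone should be enough.

\begin{conjecture}[Graham and H\"aggkvist]\label{conj}
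If $T$ is a tree with $m$ edges, then every $2m$-regular graph and every $m$-regular bipartite graph has a $T$-decomposition.
\end{conjecture}

Far less is known about this conjecture. There are results for particular hosts, such as hypercubes~\cite{Fink}, and for particular trees, such as double stars in bipartite hosts~\cite{JTT} and the path with four edges in $8$-regular hosts~\cite{BT}. Montgomery, M\"uyesser, Pokrovskiy and Sudakov~\cite{MMPS} found approximate decompositions of arbitrary regular graphs into long paths.

Results for arbitrary trees in unstructured hosts have relied on large girth. In 1989 H\"aggkvist~\cite{Haggkvist} showed that a $2m$-regular graph has a $T$-decomposition if its girth is at least the diameter of $T$. Snevily~\cite{Snevily}, and later Jao, Kostochka and West~\cite{JKW}, developed this approach to allow short cycles when the host has a suitable factorisation, as certain Cartesian products do. When $T$ is a path, Kouider and Lonc~\cite{KL} lowered the required girth to $(m+3)/2$. In this paper we show that the girth need not depend on the tree at all.

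\subsection{Main result}

\begin{theorem}[main result]\label{thm:main}
There is an absolute constant $g_0$ such that the following holds for every $m\ge1$ and every tree $T$ with $m$ edges. If $G$ has girth at least $g_0$, and is either $2m$-regular, or $m$-regular and bipartite, then $G$ has a $T$-decomposition.
\end{theorem}

There is no restriction on the degrees of $T$, and none on the order, connectivity or expansion of $G$. By Petersen's theorem a $2r$-regular graph splits into regular spanning subgraphs of any even degrees summing to $2r$, so we can also use several trees at once.

\begin{corollary}
If the trees $T_1,\dots,T_k$ have $r$ edges in total, then every $2r$-regular graph with $n$ vertices and girth at least $g_0$ decomposes into $n$ copies of each $T_i$. \qed
\end{corollary}

To compare Theorem~\ref{thm:main} with H\"aggkvist's result, recall that a typical labelled tree with $m$ edges has diameter of order $\sqrt m$ (see~\cite{RS}). For such a tree his result applies only to hosts with $m^{\Omega(\sqrt m)}$ vertices, whereas hosts of girth at least $g_0$ exist with $m^{O(1)}$ vertices~\cite{ES}. On the other hand, our constant is very large, and we do not settle Conjecture~\ref{conj} for graphs with short cycles.

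\subsection{Proof outline}

We start as in~\cite{Haggkvist,Snevily}. We pass to an $m$-regular bipartite graph $H$, split it into perfect matchings, and give one matching to each edge of $T$. Following the matchings decomposes $G$ into homomorphic images of $T$. We must choose the matchings so that no path of $T$ closes up into a cycle.

We cannot simply delete the dangerous edges before choosing each matching, since removing even one edge at each vertex of a regular bipartite graph can destroy all its perfect matchings. However, dangerous \emph{pairs} of adjacent edges can be avoided. We therefore choose the matchings for a star of $T$ together, by a rounding argument in the style of Beck and Fiala~\cite{BF}. To keep the degrees exact, this argument gives up control of a few edges at each vertex on one side of $H$. A second rounding then ensures that at most one of these is used at each such vertex. Thus every surviving pair contains an edge that we did control.

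We work upwards through $T$, one star at a time. The girth condition leaves only polynomially many ways for a path to close up near a given vertex, and each star reduces our bound on this number by a factor $m^{1/13}$. So a bounded number of consecutive stars removes them all.

The rounding needs spare edges, so we postpone at least $m^{1/3}$ edges of $T$ and give them whatever matchings remain. If $T$ has many leaves we postpone the pendant edges; leaves are also embedded last in~\cite{JKKO,ABCT}. Otherwise we postpone well-separated edges of a long path whose inner vertices have degree two. We then remove the remaining collisions by reconnecting pieces of this path at random and applying the local lemma. Random reconnection of homomorphic copies was used by Bensmail, Harutyunyan, Le, Merker and Thomass\'e~\cite{BHLMT}, in hosts whose degrees are much larger than the tree.

\subsection{Organisation}

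Section~\ref{sec:prelim} contains notation and standard tools. In Section~\ref{sec:tech} we state the main technical theorem, reduce Theorem~\ref{thm:main} to it and to a lemma on trees with few leaves, and describe how the matchings are chosen. Sections~\ref{sec:const} and~\ref{sec:lemmas} give the constants and the two lemmas needed for the technical theorem, which is proved in Section~\ref{sec:prooftech}. The three lemmas are proved in Sections~\ref{sec:segment}--\ref{sec:few}, and Section~\ref{sec:concl} has some final remarks.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Graphs are finite and simple. A \emph{trail} is a walk with no repeated edge, and a \emph{$q$-factor} is a $q$-regular spanning subgraph. A \emph{leaf} is a vertex of degree one.

Our trees are rooted, with the root at the top, and the children of each vertex are linearly ordered. A vertex is \emph{even} or \emph{odd} according to its distance from the root. A path is \emph{vertical} if one of its ends is an ancestor of the other.

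We number the odd vertices in post-order. This means that each odd vertex comes after its odd descendants, and that if $z$ precedes its sibling $z'$, then all odd vertices in the subtree of $z$ come before all those in the subtree of $z'$. The \emph{time} of an edge is the number given to its odd end.

\subsection{Tools}

We use K\"onig's theorem that regular bipartite graphs decompose into perfect matchings, and the integrality theorem for network flows. We also need the following form of the local lemma~\cite{EL}. It follows from the usual asymmetric form by taking $x_E=2\mathbb{P}(E)$ for each event $E$.

\begin{lemma}[local lemma]\label{lem:lll}
Consider finitely many events, each determined by a non-empty set of variables from an independent family. Suppose that for each event $E$, the probabilities of the events sharing a variable with $E$, including $E$ itself, sum to at most $1/4$. Then with positive probability none of the events occurs.
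\end{lemma}

\subsection{Homomorphic decompositions}

The two cases of Theorem~\ref{thm:main} are treated together as follows.

\begin{setting}\label{set:host}
Let $T$ be a rooted tree with $m$ edges. Let $G$ have girth at least $g$, and be either $2m$-regular, or $m$-regular and bipartite. In the bipartite case let $H=G$, with parts $X$ and $Y$, and let $\pi$ be the identity. In the other case orient $G$ so that all in-degrees and out-degrees equal $m$. Let $X$ and $Y$ be disjoint copies of $V(G)$, let $H$ join $v\in X$ to $u\in Y$ whenever $vu$ is an arc, and let $\pi$ send each copy to its original.
\end{setting}

In both cases $H$ is $m$-regular and bipartite. The map $\pi\colon H\to G$ is a homomorphism which is bijective on edges, and injective on each of $X$ and $Y$. Call a walk in $H$ \emph{returning} if its two ends have the same image under $\pi$. A returning trail maps to a closed trail of $G$, so we have the following.
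\begin{itemize}
\item[(H1)] Every returning trail of positive length has length at least $g$.
\item[(H2)] Any two vertices of $H$ are joined by at most one trail of length less than $g/2$.
\end{itemize}
Here (H2) holds because, by (H1), the graph $H$ has girth at least $g$.

A \emph{colouring} is a partition $(M_e)_{e\in E(T)}$ of $E(H)$ into perfect matchings. Given a colouring and $v\in X$, there is a unique homomorphism $\phi_v\colon T\to H$ which sends the root to $v$ and each edge $e$ into $M_e$. It is injective on edges. For fixed $z\in V(T)$ the map $v\mapsto\phi_v(z)$ is a bijection onto $X$ if $z$ is even, and onto $Y$ if $z$ is odd. Hence the images of the $\phi_v$ partition $E(H)$. If every $\pi\circ\phi_v$ is injective, we obtain a $T$-decomposition of $G$.

\section{Main technical theorem and the colouring algorithm}\label{sec:tech}

For trees with few leaves we will need to control sequences of edges which are not paths of $T$.

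\begin{definition}[word]
A \emph{word} is a sequence $w=(e_1,\dots,e_k)$ of directed edges of $T$, in which the head of each $e_i$ with $i<k$ has the same parity as the tail of $e_{i+1}$. Its entries are called \emph{letters}. Letters may repeat, and are counted with multiplicity. A \emph{subword} consists of consecutive letters.

Given a colouring, a walk of length $k$ in $H$ \emph{follows} $w$ if for each $i$ its $i$th step uses an edge of $M_{e_i}$, and starts in $X$ exactly when the tail of $e_i$ is even.
\end{definition}

The postponed edges form a set $F\subseteq E(T)$. We call these edges, and the corresponding letters, \emph{free}.

\begin{definition}[tame word]\label{def:tame}
A word is \emph{$L$-tame} if it has at most $10$ free letters and contains disjoint subwords $R_1,\dots,R_k$, with $k\le3$, such that
\begin{itemize}
\item[(W1)] each $R_s$ is a vertical path of $T$, traversed upwards or downwards, and these paths have total length at least $L$;
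\item[(W2)] for each $s$, at most one letter outside $R_1,\dots,R_s$ has time at least the smallest time in $R_s$.
\end{itemize}
\end{definition}

\begin{theorem}[main technical theorem]\label{thm:tech}
There are constants $L$, $g$ and $m_0$, with $L$ even and $g\ge L$, such that the following holds in Setting~\ref{set:host} for all $m\ge m_0$. Suppose that $F\subseteq E(T)$, that $|F|\ge m^{1/3}$, and that $T$ has at most $|F|$ leaves. Let $\cW$ be a family of at most $m^{15}$ words, each $L$-tame. Then there is a colouring in which no returning walk follows a word of $\cW$.
\end{theorem}

The basic examples of tame words are long paths.

\begin{lemma}\label{lem:paths}
A directed path in $T$ with at least $L$ edges, of which at most $10$ are free, is $L$-tame.
\end{lemma}

\begin{proof}
If the path is vertical, take it as $R_1$. Otherwise split it at its highest vertex $z$. Let $R_1$ be the part through the later child of $z$, and $R_2$ the other part. Every edge of $R_2$, except perhaps the one at $z$, has smaller time than every edge of $R_1$.
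\end{proof}

In Section~\ref{sec:few} we derive the following lemma from Theorem~\ref{thm:tech}.

\begin{lemma}[few leaves lemma]\label{lem:few}
Assume Setting~\ref{set:host}, with $g$ as in Theorem~\ref{thm:tech} and $m$ sufficiently large. If $T$ has fewer than $m^{1/3}$ leaves, then $G$ has a $T$-decomposition.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $m_1\ge2$ so that Theorem~\ref{thm:tech} and Lemma~\ref{lem:few} apply for $m\ge m_1$, and let $g_0=\max\{g,m_1\}$. Suppose that for some colouring, $\pi\circ\phi_v$ identifies two vertices of $T$. The path between them is then mapped by $\phi_v$ to a returning trail which follows that path. By (H1), its length is at least $g_0$.

For $m<m_1$ this is impossible, so any colouring gives a $T$-decomposition. For $m\ge m_1$ we may assume, by Lemma~\ref{lem:few}, that $T$ has at least $m^{1/3}$ leaves. Let $F$ be the set of edges incident with leaves, and let $\cW$ consist of all directed paths in $T$ of length at least $L$. There are at most $(m+1)^2$ such paths. Each has at most two free edges, so is $L$-tame by Lemma~\ref{lem:paths}. Since $g_0\ge L$, the colouring given by Theorem~\ref{thm:tech} makes every $\pi\circ\phi_v$ injective.
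\end{proof}

We now describe the algorithm behind Theorem~\ref{thm:tech}. Put $d=|F|$. We can only control about $\sqrt d$ matchings at once, so at vertices of high degree we must choose which edges to control. Call an odd vertex \emph{big} if its degree exceeds $\sqrt d+2$. A non-free edge is \emph{steered} unless it joins a big vertex to a child whose subtree has no big vertex. We have the following.
\begin{itemize}
\item[(S1)] Each odd vertex is incident with at most $\sqrt d+2$ steered edges.
\item[(S2)] Each vertical path has at most one edge which is neither free nor steered.
\end{itemize}
For (S1), note that the sum of $\deg(z)-2$ over the vertices $z$ of degree at least three is less than the number of leaves. So there are fewer than $\sqrt d$ big vertices, and a big vertex has fewer than $\sqrt d$ steered edges to children. For (S2), if there were two such edges, then the big end of the lower one would lie in the subtree below the upper one.

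\medskip
\noindent\textbf{Algorithm} \emph{ColourStars}. Start with $R=H$. For each odd vertex $y$ in order, perform the following \emph{step $y$}.
\begin{enumerate}
\item Let $q$ be the number of steered edges at $y$. Choose a $q$-factor $Q$ of $R$, split it into perfect matchings, and assign these to the steered edges at $y$. Delete the edges of $Q$ from $R$.
\item To each other non-free edge at $y$ in turn, assign any perfect matching of $R$, and delete it from $R$.
\end{enumerate}
At the end, split $R$ into $d$ perfect matchings and assign them to the free edges.
\medskip

The graph $R$ is always regular of degree at least $d$, and the output is a colouring. The only choices which matter are the factors $Q$. We specify them in Section~\ref{sec:prooftech}.

\section{Constants}\label{sec:const}

We make no attempt to optimise the constants. Set
\[
\mathcal P=\{10^{3},10^6,\dots,10^{48}\},\qquad J=400\cdot10^{48},\qquad L=3J,\qquad g=5J .
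\]
Each word will be dealt with along $400p$ consecutive stars, for some $p\in\mathcal P$, so $J$ bounds the number of stars used for one word. We take $m_0$ large enough that, whenever $m\ge m_0$ and $d\ge m^{1/3}$, the integer $a=\lceil d^{1/4}\rceil$ satisfies
\begin{equation}\label{eq:const}
a\ge4\qquad\text{and}\qquad \frac{2(\sqrt d+2)a}{d}+\frac{8J^3}{a}\le m^{-1/13}.
\end{equation}
This is possible because the last sum is $O(d^{-1/4})=O(m^{-1/12})$.

\section{Main lemmas}\label{sec:lemmas}

The first lemma finds, in each tame word, a long steered stretch which the algorithm reaches only after nearly all the other letters have received their matchings. A \emph{climb} is a vertical path with both ends even and all edges steered, traversed in either direction.

\begin{lemma}[segment lemma]\label{lem:segment}
For every $L$-tame word $w$ there are $p\in\mathcal P$ and a subword $S$ with the following properties. The subword $S$ is a climb with $400p$ odd vertices. At most $p-17$ letters of $w$ outside $S$ are free or have time at least the smallest time in $S$.
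\end{lemma}

The second lemma chooses the factors $Q$. In a bipartite graph with parts $X$ and $Y$, a \emph{cherry at $u\in Y$} is an unordered pair of distinct edges incident with $u$.

\begin{lemma}[rounding lemma]\label{lem:round}
Let $R$ be an $r$-regular bipartite graph with parts $X$ and $Y$. Let $q\ge1$ and $a\ge4$ be integers with $qa\le r$, and let $\Lambda>0$. Let $(f_\tau)$ be a finite family of non-negative functions on the cherries of $R$ such that
\begin{itemize}
\item[(R1)] $\sum_c f_\tau(c)\le1$ for each $\tau$;
\item[(R2)] $\sum_\tau\sum_{c\text{ at }u}f_\tau(c)\le\Lambda$ for each $u\in Y$.
\end{itemize}
Then $R$ has a $q$-factor $Q$ such that, for every $\tau$,
\[
\sum_{c\subseteq E(Q)}f_\tau(c)\le\frac{2qa}{r}+\frac{8\Lambda}{a}.
\]
\end{lemma}

The bound depends neither on the order of $R$ nor on the number of functions. This is why we need no bound on the order of $G$.

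\section{Proof of the main technical theorem}\label{sec:prooftech}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
For each $w\in\cW$ fix $p$ and $S$ as in Lemma~\ref{lem:segment}, and call $S$ the \emph{segment} of $w$. The reverse of a returning walk is returning, so by reversing $w$ if necessary we may assume that $S$ runs upwards. Write it as
\[
x_0\,y_1\,x_1\cdots y_j\,x_j,\qquad j=400p,
\]
where the $y_i$ are odd. For an odd vertex $y$ and $1\le i\le j$, let $\cW(j,i,y)$ consist of the words whose segment has $j$ odd vertices, the $i$th of which is $y$. In every segment $y_i$ is the grandparent of $y_{i-1}$. Hence for $2\le i\le j$ we have the disjoint union
\begin{equation}\label{eq:union}
\cW(j,i,y)=\bigcup_{y'\text{ a grandchild of }y}\cW(j,i-1,y').
\end{equation}

We run \emph{ColourStars}. Consider a word $w$ just before step $y_1$. Call a letter \emph{known} if its matching has been chosen by then. By Lemma~\ref{lem:segment}, at most $p-17$ letters outside the segment are unknown. Consider the returning walks which follow $w$, except that for each unknown letter they may use any edge of $H$ in the correct direction. A \emph{threat} for $w$ is a trail
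\[
v_0\,u_1\,v_1\cdots u_j\,v_j
\]
which is the part corresponding to the segment in such a walk. Here $v_i\in X$ and $u_i\in Y$. The threat is \emph{$i$-surviving} if for every $s\le i$ the algorithm puts $v_{s-1}u_s$ into $M_{x_{s-1}y_s}$ and $u_sv_s$ into $M_{y_sx_s}$. This is decided by the end of step $y_i$. Every threat is $0$-surviving.

Suppose that a returning walk follows $w$ in the final colouring. Its part corresponding to the segment uses distinct matchings, so it is a trail, and hence a $j$-surviving threat. It therefore suffices to leave no $j$-surviving threats.

Call an index $k$ \emph{late} if $j-13p<k\le j$, and put
\[
W_{j,i}=m^{(j-i)/13-16}\qquad(0\le i\le j).
\]

\begin{claim}\label{cl:count}
For each $w\in\cW$ and $u\in Y$ the following hold, whatever the algorithm chooses.
\begin{itemize}
\item[(a)] If $k$ is late, at most $W_{j,0}$ threats for $w$ have $u_k=u$.
\item[(b)] If $1\le i\le j-13p$, at most $W_{j,i-1}$ of the $(i-1)$-surviving threats for $w$ have $u_i=u$.
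\end{itemize}
\end{claim}

\begin{proof}
We first show that at most $m^{p-17}$ threats have a given $v_0$. Trace the returning walk backwards from $v_0$ to its first vertex. This determines its last vertex, because $\pi$ is injective on each side of $H$. Now trace backwards from the last vertex to $v_j$. There is one choice at each known letter and there are $m$ at each unknown letter, so there are at most $m^{p-17}$ possibilities for $v_j$. Since $2j<g/2$, by (H2) the two ends determine the threat. In the same way, at most $m^{p-17}$ threats have a given $v_j$.

For (a), given $u_k$ there are at most $m^{2(j-k)+1}\le m^{26p}$ choices for $v_j$. This gives at most $m^{27p-17}\le W_{j,0}$ threats, as $j/13\ge27p$.

For (b), given $u_i$ there are $m$ choices for $v_{i-1}$. In an $(i-1)$-surviving threat, $v_{i-1}$ determines $v_0$. This gives at most $m^{p-16}\le W_{j,i-1}$ threats, as $j-i\ge13p$.
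\end{proof}

For $\mathcal G\subseteq\cW$, a \emph{threat for $\mathcal G$} is a pair consisting of a word in $\mathcal G$ and a threat for that word.

\begin{claim}\label{cl:inv}
The factors $Q$ can be chosen so that the following holds after each step $y$. For all $1\le i\le j$, all late $k$ and all $u\in Y$, the number of $i$-surviving threats for $\cW(j,i,y)$ with $u_k=u$ is at most $|\cW(j,i,y)|\,W_{j,i}$.
\end{claim}

\begin{proof}
Suppose this holds for all steps before $y$. Consider a non-empty family $\mathcal G=\cW(j,i,y)$, and let $\Theta$ be the set of its $(i-1)$-surviving threats. For every late $k$ and every $u\in Y$ we have
\begin{equation}\label{eq:before}
\big|\{\theta\in\Theta: u_k=u\}\big|\le|\mathcal G|\,W_{j,i-1}.
\end{equation}
For $i=1$ this follows from Claim~\ref{cl:count}(a). For $i\ge2$ it follows from~\eqref{eq:union} and the statement for the grandchildren of $y$. Inequality~\eqref{eq:before} also holds for $k=i$: we have just shown this if $i$ is late, and otherwise it follows from Claim~\ref{cl:count}(b).

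For each such $\mathcal G$, each late $k$ and each $u\in Y$, define a function on the cherries of the current graph $R$ by
\[
f_{j,i,k,u}(c)=\frac{\big|\{\theta\in\Theta: u_k=u\text{ and }\{v_{i-1}u_i,u_iv_i\}=c\}\big|}{|\mathcal G|\,W_{j,i-1}}.
\]
These functions satisfy (R1) by~\eqref{eq:before}. For fixed $(j,i,k)$ and $u'\in Y$, the sum of $f_{j,i,k,u}(c)$ over all $u$ and all cherries $c$ at $u'$ is at most $1$, by the case $k=i$ of~\eqref{eq:before}. There are at most $J^3$ triples $(j,i,k)$, so (R2) holds with $\Lambda=J^3$.

If $y$ has no steered edge, then all the families $\cW(j,i,y)$ are empty and there is nothing to prove. Otherwise $1\le q\le\sqrt d+2$ by (S1), and $R$ has degree $r\ge d$. By~\eqref{eq:const} we may apply Lemma~\ref{lem:round} with $a=\lceil d^{1/4}\rceil$. We obtain a $q$-factor $Q$ whose cherries have total weight at most $m^{-1/13}$ under each of our functions.

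A threat in $\Theta$ can only be $i$-surviving if both $v_{i-1}u_i$ and $u_iv_i$ lie in $Q$, since the corresponding edges of $T$ are steered. So at most $m^{-1/13}|\mathcal G|W_{j,i-1}=|\mathcal G|W_{j,i}$ of the $i$-surviving threats have $u_k=u$.
\end{proof}

Finally, take $i=k=j$ in Claim~\ref{cl:inv}. For each $y$ and $u$, the number of $j$-surviving threats for $\cW(j,j,y)$ with $u_j=u$ is at most $m^{15}\cdot m^{-16}<1$. So there are none.
\end{proof}

\section{Proof of the segment lemma}\label{sec:segment}

\begin{proof}[Proof of Lemma~\ref{lem:segment}]
Let $R_1,\dots,R_k$ be as in Definition~\ref{def:tame}. In each $R_s$, pair the two letters at each interior odd vertex. Discard the unpaired letters, of which there are at most $6$ in total. Also discard every pair containing a letter which is not steered. By (S2) and the bound on free letters, there are at most $13$ such pairs.

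We have discarded at most $32$ letters, and what remains of the $R_s$ forms at most $16$ climbs. List them as $P_1,P_2,\dots$, taking first those in $R_1$, then those in $R_2$, and then those in $R_3$, each time from top to bottom.

Some $P_i$ has at least $400\cdot10^{3i}$ odd vertices. Otherwise the total length of the $R_s$ would be at most
\[
32+800\sum_{i=1}^{16}10^{3i}<L,
\]
contrary to (W1). Take the least such $i$ and put $p=10^{3i}$. Let $S$ consist of the top $800p$ edges of $P_i$.

Suppose that $P_i$ lies in $R_s$. The letters of $R_s$ below $S$ have smaller time than all letters of $S$. So a letter outside $S$ which is free, or has time at least the smallest time in $S$, is of one of four kinds. It is free, or it was discarded, or it is the exception allowed by (W2) for $R_s$, or it lies in one of $P_1,\dots,P_{i-1}$. By the choice of $i$, the number of such letters is at most
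\[
10+32+1+800\sum_{1\le i'<i}10^{3i'}\le43+0.81p\le p-17. \qedhere
\]
\end{proof}

\section{Proof of the rounding lemma}\label{sec:round}

We first round the constant fractional $qa$-factor of $R$, using the dimension count of Beck and Fiala~\cite{BF}, until it is integral apart from at most $a$ edges at each vertex of $Y$. We then extract a $q$-factor which uses at most one of these edges at each vertex of $Y$.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
For an edge $e$, let $h_\tau(e)$ be the sum of $f_\tau(c)$ over the cherries $c$ containing $e$. By (R1) and (R2),
\begin{equation}\label{eq:h}
\sum_e h_\tau(e)\le2\quad\text{for each }\tau,\qquad
\sum_\tau\sum_{e\ni u}h_\tau(e)\le2\Lambda\quad\text{for each }u\in Y.
\end{equation}

We maintain a vector $x\in[0,1]^{E(R)}$ whose sum at every vertex is $qa$. Initially $x_e=qa/r$ for all $e$. An edge is \emph{floating} if $0<x_e<1$, and only floating edges will have their values changed. A vertex $u\in Y$ is \emph{crowded} if it is incident with more than $a$ floating edges. At the first moment when $u$ is not crowded, we declare the edges then floating at $u$ to be \emph{exceptional}, and they remain so. An edge is \emph{live} if it is floating and not exceptional. Thus the live edges are exactly the floating edges at crowded vertices. An index $\tau$ is \emph{active} if
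\[
\sum_{e\text{ live}}h_\tau(e)>\frac{8\Lambda}{a}.
\]

Suppose that there are $b\ge1$ crowded vertices. Let $\Phi$ be the number of floating edges and $\lambda$ the number of live edges, so that $\lambda>ab$. We look for a non-zero vector $\delta$, supported on the floating edges, such that
\[
\sum_{e\ni v}\delta_e=0\quad\text{for every vertex }v,\qquad
\sum_{e\text{ live}}h_\tau(e)\delta_e=0\quad\text{for every active }\tau.
\]
Since $qa$ is an integer, a vertex incident with a floating edge is incident with at least two. So $X$ contributes at most $\Phi/2$ non-trivial equations, and $Y$ contributes at most $(\Phi-\lambda)/2+b$. By~\eqref{eq:h}, there are at most $2\Lambda b/(8\Lambda/a)=ab/4$ active indices. As $a\ge4$, the number of non-trivial equations is at most
\[
\Phi-\frac{\lambda}{2}+b+\frac{ab}{4}\le\Phi-\frac{\lambda-ab}{2}<\Phi .
\]
Hence $\delta$ exists. Move $x$ in direction $\delta$ until some floating edge reaches $0$ or $1$, update the definitions, and repeat. Each move reduces the number of floating edges, so eventually no vertex is crowded. At that point every non-exceptional edge has value $0$ or $1$, and each $u\in Y$ is incident with at most $a$ exceptional edges.

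Fix $\tau$, and consider the sum of $h_\tau(e)x_e$ over the non-exceptional edges. By~\eqref{eq:h} it is initially at most $2qa/r$. Declaring edges exceptional cannot increase it, and moves made while $\tau$ is active do not change it. From the first moment when $\tau$ is inactive, it can increase in total by at most the $h_\tau$-weight of the edges then live, which is at most $8\Lambda/a$. Writing $E_1$ for the set of non-exceptional edges with final value $1$, we conclude that
\begin{equation}\label{eq:E1}
\sum_{e\in E_1}h_\tau(e)\le\frac{2qa}{r}+\frac{8\Lambda}{a}.
\end{equation}

Now form a network with a source, a sink, the vertices of $R$, and an extra vertex $u^*$ for each $u\in Y$. There are arcs of capacity $q$ from the source to each vertex of $X$, and from each vertex of $Y$ to the sink. The other arcs have capacity $1$. They are an arc $vu$ for each edge $vu\in E_1$, an arc $vu^*$ for each exceptional edge $vu$, and an arc $u^*u$ for each $u\in Y$.

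The vector $x/a$ defines a flow of value $q|X|$ in this network. It respects the capacity of $u^*u$ because $u$ has at most $a$ exceptional edges. So there is an integral flow of the same value. This gives a $q$-factor $Q$ which consists of edges of $E_1$ and at most one exceptional edge at each vertex of $Y$.

Every cherry in $Q$ therefore contains an edge of $E_1$. Hence the total $f_\tau$-weight of these cherries is at most the left-hand side of~\eqref{eq:E1}.
\end{proof}

\section{Proof of the few leaves lemma}\label{sec:few}

When $T$ has few leaves we place the free edges on one long path. Some paths of $T$ then contain many free edges and are not tame. We use Theorem~\ref{thm:tech} to deal with the paths that contain few free edges, and also to prepare a system of switches which deals with the others.

\begin{proof}[Proof of Lemma~\ref{lem:few}]
A tree with $\ell\ge2$ leaves is the edge-disjoint union of at most $2\ell-3$ paths whose interior vertices have degree two. So $T$ has such a path of length at least $m^{2/3}/2$. Put
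\[
d=\lceil m^{1/3}\rceil,\qquad K=\lceil4\log_2m\rceil,\qquad N=dK.
\]
As $m$ is large, this path has a subpath of length $2NL$. Root $T$ at the midpoint $\rho$ of the subpath.

Cut the two halves of the subpath into paths $A_1,\dots,A_N$ and $B_1,\dots,B_N$ of length $L$, numbered upwards towards $\rho$. We call $A_i$ and $B_i$ the \emph{beads of level $i$}. Since $L$ is even, the ends of all beads are even. For $1\le i<N$, the common vertex of $A_i$ and $A_{i+1}$, and that of $B_i$ and $B_{i+1}$, are the \emph{junctions of level $i$}. Let $T_A$ and $T_B$ be the subtrees rooted at the lower ends of $A_1$ and $B_1$. Order the two children of $\rho$ so that the times of edges increase from each member of the list
\begin{equation}\label{eq:list}
T_A,\ A_1,\ \dots,\ A_N,\ T_B,\ B_1,\ \dots,\ B_N
\end{equation}
to the next. Let $F$ consist of one edge from each $A_i$ with $K\mid i$. Then $|F|=d$.

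Edges of $A_i$ and $B_i$ at the same distance from $\rho$ are \emph{twins}. Let $P$ be a directed path in $T$. A \emph{variant} of $P$ is a word obtained as follows. For each bead containing edges of $P$, either keep these edges or replace them all by their twins, preserving the upward or downward direction. If $\rho$ is an interior vertex of $P$, we require the same decision for $A_N$ and $B_N$. Let $t(P)$ be the number of junctions in the interior of $P$. Then $P$ has at most $2^{t(P)+1}$ variants.

Let $\cW$ consist of the following words.
\begin{itemize}
\item[(i)] All variants of directed paths $P$ with length at least $L$ and $t(P)\le3K+1$.
\item[(ii)] For $1\le i\le i'\le N$ with $i'-i<K$, all words which go up through $C_i,\dots,C_{i'-1},A_{i'}$ and then down through $B_{i'},C'_{i'-1},\dots,C'_i$, where $C_s,C'_s\in\{A_s,B_s\}$.
\end{itemize}
Since $2^K\le2m^4$, we have $|\cW|\le(m+1)^22^{3K+2}+N4^K\le m^{15}$.

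\begin{claim}
Every word in $\cW$ is $L$-tame.
\end{claim}

\begin{proof}
A word of type (ii) has at most two free letters. We take $R_1=B_{i'}$, as all its other letters have smaller times.

Let $w$ be a variant of $P$ as in (i). The path $P$ has edges in at most $3K+3$ beads, which form at most two runs of consecutive levels. So $w$ has at most $10$ free letters. If $P$ lies in $T_A$ or $T_B$, we apply Lemma~\ref{lem:paths}. Otherwise $w$ splits into vertical subwords, which we call \emph{portions}, one for each member of~\eqref{eq:list} in which $P$ has edges. Each portion lies in one member of~\eqref{eq:list}, and all portions except the first and last are whole beads. By the rule at $\rho$, at most one portion lies in $B_N$.

If some portion is all of $B_N$, take it as $R_1$. If not, the portions lie in distinct members of~\eqref{eq:list}. Indeed, this is clear unless $\rho$ is interior to $P$. In that case the portion in $B_N$ is the first or last, so all other portions come from one side of $\rho$.

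List the portions in decreasing order of time. Let $R_1,\dots,R_k$ be those up to and including the first whole bead, or all of them if there is no whole bead. Then $k\le3$, and (W1) and (W2) hold.
\end{proof}

Apply Theorem~\ref{thm:tech} to $F$ and $\cW$, and fix the resulting colouring. A \emph{strand of level $i$} is a walk which follows $A_i$ or $B_i$ upwards. The strands following any one bead define a permutation of $X$. For each $v\in X$ the colouring also gives a homomorphic copy of $T_A$ rooted at $v$, and one of $T_B$. These copies and the strands together partition $E(H)$.

\begin{claim}\label{cl:spread}
Fix $v\in X$ and $K$ consecutive levels. Choose one bead on each of these levels, and follow the chosen beads upwards from $v$. The $2^K$ choices lead to $2^K$ distinct vertices. The same holds downwards.
\end{claim}

\begin{proof}
Otherwise two different choices give walks with the same lower end and the same upper end. Let $i'$ be the highest level on which the choices differ. Above this level the walks follow the same permutations, so they also meet at the top of level $i'$. They thus form a closed walk following a word of type (ii), which the colouring excludes.
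\end{proof}

For $1\le i<N$ and $v\in X$, two strands of level $i$ end at $v$ and two strands of level $i+1$ start there. The \emph{switch} $(i,v)$ links the former to the latter by one of the two bijections. Set all switches independently and uniformly at random. Also link, at each $v\in X$, the two strands of level $N$ which end at $v$.

This joins the strands into $|X|$ trails of length $2NL$, and each vertex of $X$ occurs exactly twice as an end of these trails. The trails are thus the edges of a $2$-regular multigraph on $X$, possibly with loops. Direct them so that each vertex starts one trail and ends one trail. To each trail attach the copy of $T_A$ rooted at its start, and the copy of $T_B$ rooted at its end.

We obtain $|X|$ homomorphisms $\psi\colon T\to H$, each injective on edges, whose images partition $E(H)$. For each directed path $P$ in $T$, the trail $\psi(P)$ follows a variant of $P$. It remains to set the switches so that every $\pi\circ\psi$ is injective.

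Call a triple $(P,w,Z)$ \emph{bad} if $P$ is a directed path with $t(P)\ge3K+2$, the word $w$ is a variant of $P$, and $Z$ is a returning walk which follows $w$ and has distinct interior vertices. Consider a junction of level $i$ interior to $P$, and let $v$ be the corresponding vertex of $Z$. The word $w$ specifies a strand of level $i$ ending at $v$ and a strand of level $i+1$ starting at $v$. Exactly one setting of the switch $(i,v)$ links them. Let $E(P,w,Z)$ be the event that all these switches have the specified settings. The switches are distinct, so this event has probability $2^{-t(P)}$.

Suppose that some $\pi\circ\psi$ is not injective. Let $P$ be a shortest path of positive length in $T$ whose ends have the same image. Then $Z=\psi(P)$ is a returning trail with distinct interior vertices, and it follows a variant $w$ of $P$. By (H1) its length is at least $g\ge L$. Since $w$ cannot be of type (i), we have $t(P)\ge3K+2$. So $(P,w,Z)$ is bad and $E(P,w,Z)$ occurs. It is therefore enough to avoid all these events.

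Fix a switch $(i,v)$. We bound the sum of the probabilities of the events which involve it. There are at most $(m+1)^2$ choices for $P$, and at most two for the junction $z$ of level $i$ at which $Z$ is to be at $v$. Given $P$ and $z$, each variant $w$ determines $Z$.

The vertices $z$ and $\rho$ cut $P$ into at most three subpaths. There are at least $3K+1$ interior junctions other than $z$, so one subpath contains at least $K+1$ of them. It therefore contains $K$ whole beads on consecutive levels less than $N$, all on one side of $z$.

Fix the decisions for all other beads. The end of $Z$ on the other side of $z$ is then fixed. By Claim~\ref{cl:spread}, the $2^K$ decisions for our $K$ beads give $2^K$ distinct values for the remaining end. These values lie on one side of $H$, where $\pi$ is injective, so at most one of them makes $Z$ returning. Hence at most $2^{t(P)+1-K}$ variants give a bad triple, and their events have total probability at most $2^{1-K}$.

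The events involving $(i,v)$ thus have total probability at most
\[
2(m+1)^2\cdot2^{1-K}\le\frac{4(m+1)^2}{m^4}\le\frac1{4m}.
\]
Each event involves fewer than $m$ switches. By Lemma~\ref{lem:lll}, some setting of the switches avoids all the events, and this gives a $T$-decomposition of $G$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

When $G$ is $2m$-regular and $T$ has at least $m^{1/3}$ leaves, our decomposition comes directly from a colouring. In this case every vertex of $G$ is the image of each vertex of $T$ in exactly one copy.

The girth is used only through (H1) and (H2). The first excludes collisions along short paths of $T$, and the second bounds the number of threats. The rounding lemma holds in every regular bipartite graph. However, it gains only a small power of $m$ at each star, whereas a uniformly random choice would place a given pair of edges in two prescribed matchings with probability about $m^{-2}$. Our argument therefore does not reach graphs of girth five, which seem a natural next case of Conjecture~\ref{conj}.

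\end{document}
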